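\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\ave}[1]{\langle #1\rangle}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\bmo}{\operatorname{bmo}}
\newcommand{\Ms}{M_{\mathrm{str}}}
\newcommand{\ud}{\,\mathrm{d}}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{exmp}[equation]{Example}

\title[Weighted inequalities for arbitrary multi-parameter dilations]
{Weighted inequalities for multilinear singular integrals and commutators
under arbitrary multi-parameter dilations}
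\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every translation and dilation invariant basis of axis-parallel
rectangles is a Muckenhoupt basis. For each such basis we characterize the
weighted estimates of the associated multilinear multipliers, in the full
quasi-Banach range, and the Bloom type two-weight estimates of their commutators.
This covers Zygmund dilations and all Ricci--Stein dilation groups that contain
a contraction. The main tool is a new covering estimate.
\end{abstract}

\maketitle

\section{Introduction}

A family of dilations $x\mapsto(\delta_1x^1,\ldots,\delta_Nx^N)$ of
$\R^d=\R^{d_1}\times\cdots\times\R^{d_N}$ determines a basis of rectangles, a
maximal function and a class of singular integrals. The basic question of the
weighted theory is whether these operators are bounded as soon as the
Muckenhoupt condition holds on the rectangles of that basis.

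In product spaces, where the $\delta_a$ are independent, the answer is yes even
for multilinear operators. Li--Martikainen--Vuorinen \cite{LMV} proved this for
the genuinely multilinear weights of \cite{LOPTT}, and Airta--Li--Martikainen
\cite{ALM} added the two-weight estimates for commutators. Much less is known
when the parameters are tied together. Ricci--Stein \cite{RS} obtained unweighted
bounds for general groups of dilations, but weighted bounds have been found one
structure at a time. For flags see \cite{HLW,FLM}. For the Zygmund dilations
$(sx^1,tx^2,stx^3)$ see R. Fefferman \cite{F} on the maximal function,
Fefferman--Pipher \cite{FP} on multipliers, and \cite{DLOPW,HLMV,ALM2} on
commutators, non-convolution kernels and bilinear operators. In the Zygmund case
one can freeze $x^3$ and be left with a product weight. We know of no such
reduction even for the two-parameter group $(s^3x^1,s^2tx^2,st^2x^3,t^3x^4)$.

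Here we answer the question for all dilation structures at once. A rectangle of
\emph{scale} $\mu\in\R^N$ is a product of axis-parallel cubes
$I^a\subset\R^{d_a}$ of side lengths $2^{-\mu_a}$. A \emph{dilation structure} is
any non-empty set $\Lambda\subset\R^N$ such that
\begin{equation}\label{eq:inv}
\Lambda+\R e=\Lambda\qquad\text{for some } e\in(0,\infty)^N.
\end{equation}
A $\Lambda$-rectangle is a rectangle with scale in $\Lambda$. Thus we only ask
that the basis be invariant under translations and under one expanding group of
dilations, for instance the isotropic ones. With suprema over $\Lambda$-rectangles
and with $\ave{f}_R$ denoting the average, set
\begin{gather*}
M_\Lambda(f_1,\ldots,f_n)=\sup_R1_R\prod_{i=1}^n\ave{|f_i|}_R,\qquad
\|b\|_{\bmo_\Lambda(\nu)}=\sup_R\frac{\ave{|b-\ave{b}_R|}_R}{\ave{\nu}_R},\\
[\vec w]_{A_{\vec p}(\Lambda)}=\sup_R\ave{w^p}_R^{\frac1p}
\prod_{i=1}^n\ave{w_i^{-p_i'}}_R^{\frac1{p_i'}},\qquad
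[u]_{A_\infty(\Lambda)}=\sup_R\frac{\ave{u}_R}{\exp\ave{\log u}_R}.
\end{gather*}
Here $w=\prod_iw_i$ and $1/p=\sum_i1/p_i$.

For $\xi=(\xi_1,\ldots,\xi_n)\in(\R^d)^n$ write $\xi^a=(\xi_1^a,\ldots,\xi_n^a)$ and
$$
\rho_a(\xi)=\inf\{2^{\mu_a}\colon\mu\in\Lambda\text{ and }
|\xi^c|\le2^{\mu_c}\text{ for all }c\}.
$$
An $n$-linear \emph{$\Lambda$-multiplier} is an operator
$$
T(f_1,\ldots,f_n)(x)=\int m(\xi)\prod_{i=1}^n\widehat f_i(\xi_i)
\exp(2\pi\mathrm{i}\,x\cdot\xi_i)\ud\xi,
$$
where $m$ is smooth on the set where all $\rho_a>0$ and satisfies
\begin{equation}\label{eq:symbol}
|\partial_{\xi^1}^{\alpha_1}\cdots\partial_{\xi^N}^{\alpha_N}m(\xi)|
\le C_\alpha\prod_{a=1}^N\rho_a(\xi)^{-|\alpha_a|}\qquad\text{for all }\alpha.
\end{equation}
Conditions of this multi-norm form appear in \cite{NRSW}. The choice
$\Lambda=\R^N$ gives the multi-parameter Coifman--Meyer multipliers of
\cite{MPTT}. The class also contains the flag multipliers, the Fefferman--Pipher
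multipliers and the smooth Ricci--Stein operators, see Section \ref{sec:SIO}.

\begin{thm}\label{thm:main}
Let $\Lambda$ be a dilation structure and $T$ an $n$-linear $\Lambda$-multiplier.
Let $1<p_i\le\infty$ with $1/p=\sum_i1/p_i>0$, and let
$(w_1,\ldots,w_n)\in A_{\vec p}(\Lambda)$. For bounded compactly supported $f_i$
we have
\begin{equation}\label{eq:one}
\|M_\Lambda(f_1,\ldots,f_n)w\|_{L^p}+\|T(f_1,\ldots,f_n)w\|_{L^p}
\lesssim\prod_{i=1}^n\|f_iw_i\|_{L^{p_i}}.
\end{equation}
If also $(w_1,\ldots,\lambda_j,\ldots,w_n)\in A_{\vec p}(\Lambda)$ and
$\nu=w_j\lambda_j^{-1}\in A_\infty(\Lambda)$, then the commutator
$[b,T]_j(\vec f\,)=bT(\vec f\,)-T(f_1,\ldots,bf_j,\ldots,f_n)$ satisfies
\begin{equation}\label{eq:two}
\|[b,T]_j(f_1,\ldots,f_n)\nu^{-1}w\|_{L^p}
\lesssim\|b\|_{\bmo_\Lambda(\nu)}\prod_{i=1}^n\|f_iw_i\|_{L^{p_i}}.
\end{equation}
The conditions $\vec w\in A_{\vec p}(\Lambda)$ and $b\in\bmo_\Lambda(\nu)$ are
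necessary for the respective bounds to hold uniformly over bounded families of
symbols.
\end{thm}

Since $\rho_a\ge|\xi^a|$, the unweighted bounds are those of \cite{MPTT}. The point
is that the weights and $b$ are tested on $\Lambda$-rectangles only. As far as we
know, \eqref{eq:one} with genuinely multilinear weights is new already for Zygmund
dilations, and for general $\Lambda$ it is new even when $n=1$. We treat smooth
multipliers only, whereas \cite{LMV,ALM} allow non-convolution kernels when
$\Lambda=\R^2$.

In the theory of general bases \cite{J,P,HLP}, Muckenhoupt's theorem is either a
hypothesis or is reduced to other maximal inequalities. The case $n=1$ shows that
for rectangles it follows from invariance alone.

\begin{cor}\label{cor:muck}
Every translation and dilation invariant basis of axis-parallel rectangles in
$\R^d$ is a Muckenhoupt basis: for $1<p<\infty$ its maximal function is bounded on
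$L^p(u)$ if and only if $u$ satisfies the $A_p$ condition on that basis.
\end{cor}

Translation invariance is not enough, see Example \ref{ex:area}. The source of all
these results is the following covering estimate, which passes from single
rectangles to their union without any control of the overlap. The assumption on
minima costs nothing in applications, by Lemma \ref{lem:hull}.

\begin{thm}\label{thm:cover}
Let $\Lambda$ be a dilation structure that is closed under coordinatewise minima,
and let $0<\alpha<1$. There is $\tau>0$ with the following property. Suppose that
$|G|<\infty$, $r>1$, $v\ge0$, and $\ave{v^r}_Q\le1$ for every $\Lambda$-rectangle
$Q$ with $|Q\cap G|\ge\tau|Q|$. Then
$$
\int_{\{M_\Lambda1_G>\alpha\}}v\lesssim_{\alpha,r}|G|.
$$
\end{thm}

The proof has two ingredients. Lemma \ref{lem:part} splits $L^2$ into finitely
many pieces, on each of which an average over a $\Lambda$-rectangle acts as a
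product average in a subset of the variables. Proposition \ref{prop:wilson} is a
multi-parameter maximal form of Wilson's square function inequality \cite{W}, and
it holds for arbitrary weights. Once Theorem \ref{thm:cover} is known, an atomic
decomposition in the manner of Chang--Fefferman \cite{CF} turns unweighted
estimates into weighted ones.

\section{Preliminaries}

Implicit constants may depend on $d$, $e$, $n$, the exponents, upper bounds for
the weight characteristics and finitely many $C_\alpha$. A weight is positive and
finite almost everywhere. We usually drop $\Lambda$ from the names of the classes.

\subsection{Dyadic and multi-parameter notation}
Inequalities, minima and integer parts of vectors are taken coordinatewise, and
$2^\mu x=(2^{\mu_a}x^a)_a$. For $B\subset\{1,\ldots,N\}$ let $\mu_B=(\mu_a)_{a\in B}$.
Let $E_k^a$ be the averaging operator in $x^a$ over dyadic cubes of side length
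$2^{-k}$, and let $\Delta_k^a=E_{k+1}^a-E_k^a$. For integer vectors $k$ put
$$
E_k^B=\prod_{a\in B}E_{k_a}^a,\qquad\Delta_k^B=\prod_{a\in B}\Delta_{k_a}^a,
$$
and omit $B$ when it is the full set. The strong maximal function is denoted by $\Ms$.

A rectangle is \emph{near} $\Lambda$ if its scale is within $\ell^\infty$ distance
$10$ of $\Lambda$. By \eqref{eq:inv}, such a rectangle $R$ lies in a
$\Lambda$-rectangle of measure at most $C_0|R|$. Given a $\Lambda$-rectangle $R$ of
scale $\mu$, let $\calF(R)$ consist of the rectangles obtained by partitioning $R$ at
the scales $\mu+\fl{se}$, $s=0,1,\ldots$. These partitions are nested and generate
the Borel subsets of $R$, and their members are near $\Lambda$. Enlarging $C_0$, we
may assume that a parent has at most $C_0$ times the measure of its child.

\subsection{Weights}
Write $\ave{u}_{s,R}=\ave{u^s}_R^{1/s}$ and $\gamma_R(u)=\exp\ave{\log u}_R$. The
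geometric mean $\gamma_R$ is multiplicative, and $\gamma_R(u)\le\ave{u}_{s,R}$ by
Jensen's inequality. The condition $u^s\in A_\infty$ says that
$\ave{u}_{s,R}\lesssim\gamma_R(u)$.

\begin{lem}\label{lem:RH}
If $u\in A_\infty$, there is $r>1$ such that all $R$ near $\Lambda$ satisfy
$$
\ave{|\log u-\ave{\log u}_R|}_R\lesssim1,\qquad\ave{u}_{r,R}\lesssim\gamma_R(u).
$$
Moreover, $\vec w\in A_{\vec p}$ if and only if $w^p$ and all $w_i^{-p_i'}$ belong to
$A_\infty$.
\end{lem}

\begin{proof}
If $\ave{u}_Q\le C\gamma_Q(u)$, then $\log_+z\le z$ shows that $\log u$ has mean
oscillation at most $2C$ on $Q$. Consequently
\begin{equation}\label{eq:sub}
\ave{u}_R\sim\gamma_R(u)\sim\gamma_Q(u)\qquad\text{if }R\subset Q\text{ and }|Q|\lesssim|R|.
\end{equation}
So the $A_\infty$ condition holds near $\Lambda$. The reverse H\"older inequality on
a $\Lambda$-rectangle $R$ is now the classical dyadic one, for the regular filtration
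$\calF(R)$. It extends to rectangles near $\Lambda$ by \eqref{eq:sub}.

For the last claim, note first that $\vec w\in A_{\vec p}$ makes $\log_+w$ and all
$\log_-w_i$ locally integrable, and hence also all $\log w_i$. Then observe that
$$
\ave{w}_{p,R}\prod_i\ave{w_i^{-1}}_{p_i',R}
=\frac{\ave{w}_{p,R}}{\gamma_R(w)}
\prod_i\frac{\ave{w_i^{-1}}_{p_i',R}}{\gamma_R(w_i^{-1})},
$$
where every factor on the right is at least one.
\end{proof}

\subsection{Square functions}\label{sec:SF}
Let $\calK\subset\Z^N$ lie within distance $2$ of $\Lambda$, and let $\calD_\calK$ be
the dyadic rectangles $R$ with scale $k(R)\in\calK$. For
$A\subset\{1,\ldots,N\}$ and a finitely supported sequence
$c=(c_R)_{R\in\calD_\calK}$ define
$$
S_Ac=\Big(\sum_{l\in\Z^A}\Big(\sum_{k(R)_A=l}|c_R|1_R\Big)^2\Big)^{\frac12},\qquad
S_A^*c=\Big(\sum_{l\in\Z^A}\sup_{k(R)_A=l}|c_R|^21_R\Big)^{\frac12}.
$$
A \emph{bump of type $A$} is a function $\phi=\phi^1\otimes\cdots\otimes\phi^N$
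supported in $[-3,3]^d$, with $\|\phi^a\|_{C^1}\le1$ for all $a$ and $\int\phi^a=0$ for
$a\in A$. For $R=2^{-k}(z+[0,1)^d)$ let $\phi_R(x)=\phi(2^kx-z)$. This function is
supported in $7R$.

\begin{lem}\label{lem:SF}
Let $1<q<\infty$.
\begin{enumerate}
\item If $F_R\subset R$ and $|F_R|\ge|R|/2$, then replacing $1_R$ by $1_{F_R}$ in
$S_Ac$ or $S_A^*c$ gives a function of comparable $L^q$ norm.
\item $\|S_A^*c\|_{L^q}\sim
\sup\{\sum_R|c_Rc_R'||R|\colon\|S_Ac'\|_{L^{q'}}\le1\}$.
\item If $\phi$ is a bump of type $A$, then
$\|\sum_Rc_R\phi_R\|_{L^q}\lesssim\|S_Ac\|_{L^q}$.
\item Suppose that $k\mapsto k_B$ is injective on $\calK$, and that each $a\in B$
lies in exactly two of the sets $B_0,\ldots,B_n\subset B$. Then
$S_{B_0}(c^1\cdots c^n)\le\prod_{i=1}^nS_{B_i}^*c^i$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the Fefferman--Stein inequality for $\Ms$ in $L^q(\ell^{r_1}(\ell^{r_2}))$,
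$1<r_1<\infty$, $1<r_2\le\infty$. It gives (1), since $1_R\le(2\Ms1_{F_R})^2$. For
(2), test against $(h_R)\in L^{q'}(\ell^2(\ell^1))$, take $c_R'=\ave{|h_R|}_R$ and use
the dual inequality.

Statement (3) follows by duality from
$\|S_A^*(|R|^{-1}\ave{f,\phi_R})\|_{L^q}\lesssim\|f\|_{L^q}$, the hybrid
square--maximal estimate of \cite{MPTT}. To obtain it, bound the pairing in the
variables outside $A$ by the strong maximal function, remove the latter by
Fefferman--Stein, and use the product Littlewood--Paley inequality in the variables
of $A$.

For (4), fix a point and dualize the outer $\ell^2$ norm. What remains is
$$
\sum_{k\in\Z^B}\prod_{i=0}^n|g_i(k_{B_i})|\le\prod_{i=0}^n\|g_i\|_{\ell^2},
$$
which follows by applying Cauchy--Schwarz in one index at a time.
\end{proof}

\section{BMO spaces}

Let $\nu\in A_\infty$. By \eqref{eq:sub}, the inequality defining $\bmo(\nu)$ extends
to rectangles near $\Lambda$. We need a weighted John--Nirenberg inequality, which we
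state in the weak form due to John and Str\"omberg \cite{S}. Put
$\epsilon_0=(8C_0)^{-1}$.

\begin{lem}\label{lem:JN}
Let $R$ be a $\Lambda$-rectangle. Suppose that for each $Q\in\calF(R)$ there is a
number $b_Q$ such that $Z_Q=\{x\in Q\colon|b-b_Q|>\ave{\nu}_Q\}$ has measure at most
$\epsilon_0|Q|$. If $0<s<\infty$ and $u^s,(u/\nu)^s\in A_\infty$, then
$$
\ave{|b-b_R|u/\nu}_{s,R}\lesssim\gamma_R(u).
$$
\end{lem}

\begin{proof}
Let the stopping children of $Q$ be the maximal $Q'\in\calF(R)$, $Q'\subset Q$, with
$|Q'\cap Z_Q|>2\epsilon_0|Q'|$. They cover almost all of $Z_Q$ and at most half of $Q$.
By maximality $|Q'\cap Z_Q|\le|Q'|/4$. So $Q'$ has a point outside $Z_Q\cup Z_{Q'}$,
and $|b_Q-b_{Q'}|\le\ave{\nu}_Q+\ave{\nu}_{Q'}$. If $\mathcal S_l$ is the $l$th
stopping generation below $R$, we get
$$
|b-b_R|1_R\le2\sum_{l\ge0}\sum_{Q\in\mathcal S_l}\ave{\nu}_Q1_Q
$$
almost everywhere. The union of $\mathcal S_l$ has measure at most $2^{-l}|R|$. By
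Lemma \ref{lem:RH} there is $\delta>0$ such that
$$
\sum_{Q\in\mathcal S_l}\ave{\nu}_Q^s\int_Q(u/\nu)^s
\lesssim\sum_{Q\in\mathcal S_l}\gamma_Q(u)^s|Q|
\le\int_{\bigcup\mathcal S_l}u^s\lesssim2^{-\delta l}\gamma_R(u)^s|R|.
$$
It remains to sum over $l$.
\end{proof}

By Chebyshev's inequality, the lemma gives for $b\in\bmo(\nu)$ that
\begin{equation}\label{eq:JN}
\ave{|b-\ave{b}_R|u/\nu}_{s,R}\lesssim\|b\|_{\bmo(\nu)}\gamma_R(u).
\end{equation}
Taking $u=\nu$, we see that $b$ is locally in $L^s$ for some $s>1$.

\begin{lem}\label{lem:hull}
Let $\Gamma$ be the set of minima of finite non-empty subsets of $\Lambda$. Then
$\Gamma$ is a dilation structure with the same functions $\rho_a$ and the same classes
$A_\infty$, $A_{\vec p}$ and $\bmo(\nu)$ as $\Lambda$, with quantitative control of the
characteristics.
\end{lem}

\begin{proof}
The invariance of $\Gamma$ and the claim about $\rho_a$ are immediate. Suppose that
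$k,l\in\Z^N$ and that $\ave{u}_Q\le C\gamma_Q(u)$ for all rectangles of scale $k$ or
$l$. Group the variables according to whether $k_a\le l_a$ or not. A rectangle of
scale $\min(k,l)$ then has the form $Q=Q'\times Q''$. It is partitioned into
rectangles $I\times Q''$ of scale $l$, and also into rectangles $Q'\times J$ of scale
$k$. Write $\operatorname{av}$ and $\operatorname{gm}$ for arithmetic and geometric
means. By the inequalities of H\"older and Jensen,
\begin{align*}
\ave{u}_Q&\le C\operatorname{av}_I\operatorname{gm}_J\gamma_{I\times J}(u)
\le C\operatorname{gm}_J\operatorname{av}_I\gamma_{I\times J}(u)\\
&\le C\operatorname{gm}_J\ave{u}_{Q'\times J}\le C^2\gamma_Q(u).
\end{align*}
Similarly, translate the grid so that $Q$ is dyadic. On $Q$ we have
$$
b-\ave{b}_Q=(b-E_lb)+E_l(b-E_kb),
$$
so the $\bmo(\nu)$ constant at scale $\min(k,l)$ is at most the sum of those at scales
$k$ and $l$.

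Each $\mu\in\Gamma$ is the minimum of at most $N$ points of $\Lambda$. Applying the
above to their integer parts gives both conditions at scale $\fl\mu$, and
\eqref{eq:sub} gives them at scale $\mu$. For $A_{\vec p}$ use Lemma \ref{lem:RH}.
\end{proof}

As $M_\Lambda\le M_\Gamma$, we may assume in the proofs of the upper bounds that
$\Lambda$ is closed under minima.

\section{Multilinear singular integrals}\label{sec:SIO}

\subsection{Examples}
The flag structure $\Lambda=\{\mu_1\ge\mu_2\}$ has $\rho_1=\max(|\xi^1|,|\xi^2|)$ and
$\rho_2=|\xi^2|$. The Zygmund structure $\Lambda=\{\mu_3=\mu_1+\mu_2\}$ has
$$
\rho_1=|\xi^1|,\qquad\rho_2=|\xi^2|,\qquad\rho_3=\max(|\xi^1||\xi^2|,|\xi^3|).
$$
The condition of \cite{FP} is stronger than \eqref{eq:symbol}, as it has
$\rho_3/\rho_1$ in place of $\rho_2$.

For any $\Lambda$, moving $\mu\in\Lambda$ in the direction $e$ shows that
\begin{equation}\label{eq:rho}
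2^{-\mu_a}\rho_a(\xi)\le(1+|2^{-\mu}\xi|)^C.
\end{equation}
Suppose now that $\Lambda$ is a subspace, so that the dilations form a group. Consider
$m(\xi)=\sum_\mu m_\mu(2^{-\mu}\xi)$, where $\mu$ runs over a lattice in $\Lambda$ and
the $m_\mu$ are uniformly Schwartz. As in \cite{RS}, assume that $m_\mu(\xi)=0$
whenever the projection of $\Lambda$ to the coordinates $\{a\colon\xi^a\ne0\}$ is not
injective. Then $m$ satisfies \eqref{eq:symbol}.

Indeed, let $\pi_ag$ be $g|_{\xi^a=0}$ times a cutoff in $\xi^a$ that equals one at
the origin. Expanding $\prod_a((1-\pi_a)+\pi_a)m_\mu$, we may assume that
$\mu\mapsto\mu_B$ is injective on $\Lambda$ and that $m_\mu$ vanishes when $\xi^a=0$
for some $a\in B$. With $r_a=2^{-\mu_a}\rho_a(\xi)\ge2^{-\mu_a}|\xi^a|$, we get from
\eqref{eq:rho} that
$$
\prod_a\rho_a^{|\alpha_a|}\,\big|\partial^\alpha[m_\mu(2^{-\mu}\xi)]\big|
\lesssim\prod_{a\in B}\min(r_a,r_a^{-1}).
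$$
The right-hand side is summable in $\mu$, uniformly in $\xi$.

\subsection{A partition of the scales}
From here to the end of Section \ref{sec:upper}, $\Lambda$ is closed under minima.
For $k\in\Z^N$ let
$$
Z_{B,k}=\{t\in\Z^N\colon t_B=k_B\text{ and }t_a<k_a\text{ for }a\notin B\}.
$$

\begin{lem}\label{lem:part}
There are sets $\calK_B\subset\fl\Lambda$, $B\subset\{1,\ldots,N\}$, such that the
$Z_{B,k}$ with $k\in\calK_B$ partition $\Z^N$, and
\begin{equation}\label{eq:key}
k\in\calK_B,\quad\mu\in\Lambda,\quad\mu_B\ge k_B\qquad\Longrightarrow\qquad\mu\ge k.
\end{equation}
In particular, $k\mapsto k_B$ is injective on $\calK_B$.
\end{lem}

\begin{proof}
For $t\in\Z^N$ the set $P(t)=\{\mu\in\Lambda\colon\mu\ge t\}$ is non-empty. Let
$k=k(t)\ge t$ be the coordinatewise minimum of $\fl\mu$ over $\mu\in P(t)$. It is
realized by $N$ points, so $k\in\fl\Lambda$. Let $B=B(t)=\{a\colon k_a=t_a\}$. Then
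$t\in Z_{B,k}$ and $P(t)=P(k)$.

Suppose that $\mu\in\Lambda$ and $\mu_B\ge t_B$, but $\mu\notin P(t)$. Then
$s=\max_a(t_a-\mu_a)/e_a$ is positive, and it is attained at some $a\notin B$. The point
$\mu+se$ lies in $P(t)$ and has $a$th coordinate $t_a$. This forces $a\in B$, a
contradiction. Hence
$$
P(k)=\{\mu\in\Lambda\colon\mu_B\ge k_B\}.
$$
For $t'\in Z_{B,k}$ the set $P(t')$ lies between the two sides of this identity.
Therefore $k(t')=k$ and $B(t')=B$, and we can take $\calK_B=\{k(t)\colon B(t)=B\}$. The
injectivity holds because two sets $Z_{B,k}$ with the same $k_B$ intersect.
\end{proof}

Let $\varphi\in C_c^\infty(-2,2)$ equal one on $[-1,1]$. Put
$\varphi_k^a=\varphi(2^{-k}|\xi^a|)$ and
$$
\Psi_{B,k}=\prod_{a\in B}(\varphi_{k_a+1}^a-\varphi_{k_a}^a)\prod_{a\notin B}\varphi_{k_a}^a.
$$
By the lemma, $\sum_B\sum_{k\in\calK_B}\Psi_{B,k}=1$ where all $\xi^a\ne0$. A
\emph{truncation} of $T$ is an operator whose symbol is a finite subsum of
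$\sum m\Psi_{B,k}$.

\subsection{Model operators}
A \emph{model operator} has the form
$$
U(f_1,\ldots,f_n)=\sum_{R\in\calD_\calK}\varepsilon_R
\prod_{i=1}^n\frac{\ave{f_i,\phi_{i,R}}}{|R|}\,\phi_{0,R},\qquad|\varepsilon_R|\le1.
$$
Here $\calK$ is finite, $\calK$ and $B_0,\ldots,B_n$ are as in Lemma \ref{lem:SF}(4), and
$\phi_i$ is a bump of type $B_i$.

\begin{prop}\label{prop:rep}
Every truncation of $T$ equals $\sum_l\omega_lU_l$, where the $U_l$ are model operators
and $\sum_l|\omega_l|^\delta\lesssim_\delta1$ for all $\delta>0$. The series converges
uniformly for integrable $f_i$.
\end{prop}

\begin{proof}
Fix $B$. On the support of $\Psi_{B,k}$ we have $|\xi^a|\ge2^{k_a}$ for $a\in B$. So
\eqref{eq:key} gives $\rho_a(\xi)\ge2^{k_a}$ for \emph{all} $a$. By \eqref{eq:symbol},
$$
(m\Psi_{B,k})(2^k\xi)=\widehat K_k(\xi)\prod_{a\in B}|\xi^a|^2
$$
with uniformly Schwartz functions $K_k$. Setting $\xi_0=-\xi_1-\cdots-\xi_n$, we have
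$$
|\xi^a|^2=-\sum_{i=1}^n\ \sum_{0\le i'\le n,\ i'\ne i}\xi_i^a\cdot\xi_{i'}^a.
$$
Thus, after rescaling, the $k$th term is a fixed linear combination of operators
\begin{equation}\label{eq:piece}
\partial^{\alpha_0}\int K_k(x-y_1,\ldots,x-y_n)\prod_{i=1}^n\partial^{\alpha_i}f_i(y_i)\ud y.
\end{equation}
Let $B_i$ be the set of $a$ for which $\partial^{\alpha_i}$ contains a derivative in
$x^a$. Each $a\in B$ lies in exactly two of these sets.

Let $h(s)=\lceil se\rceil$ for $s=0,1,\ldots$. Using differences of dilated cutoffs,
write $K_k=\sum_sK_{k,s}$, where $K_{k,s}$ is supported in
$\{|y_i^a|\le2^{h_a(s)}\text{ for all }i,a\}$ and each of its derivatives decays faster
than any exponential in $s$. A further rescaling by $2^{h(s)}$ preserves this decay and
replaces $\calK_B$ by $\calK_B-h(s)$. By \eqref{eq:inv}, this set is within distance $2$ of
$\Lambda$. So we may assume that $K_k$ in \eqref{eq:piece} is supported in $[-1,1]^{dn}$.

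Take a smooth partition of unity $\sum_{z\in\Z^d}\chi(x-z)=1$, with $\chi$ supported in
$[-1,1]^d$. Expand $\chi(x)K_k(x-y_1,\ldots,x-y_n)$ in a Fourier series of period $8$.
Multiply the series by a tensor product cutoff that equals one on $[-2,2]^{d(n+1)}$ and
is supported in $[-3,3]^{d(n+1)}$. Each term is a tensor product, and applying
$\partial^{\alpha_i}$ to its $i$th factor gives a multiple of a bump of type $B_i$. The
multiples grow polynomially in the frequency, while the Fourier coefficients decay
rapidly, uniformly in $k$. Summing over the translates by $z$ and over $k$ gives the
model operators.
\end{proof}

\section{The upper bound}\label{sec:upper}

We now prove \eqref{eq:one} and \eqref{eq:two}, assuming Theorem \ref{thm:cover}. That
theorem is used only in the following transfer of unweighted estimates.

\begin{prop}\label{prop:transfer}
Let $S$ be $S_A$ or $S_A^*$. Let $\phi_R$, $R\in\calD_\calK$, be bounded functions
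supported in $7R$ such that $\|\sum_Rc_R\phi_R\|_{L^q}\lesssim_q\|Sc\|_{L^q}$ for all
finitely supported $c$ and all $1<q<\infty$. If $0<p<\infty$ and $u^p\in A_\infty$, then
\begin{equation}\label{eq:syn1}
\Big\|u\sum_Rc_R\phi_R\Big\|_{L^p}\lesssim\|S(\gamma_R(u)c_R)\|_{L^p}.
\end{equation}
If also $\nu,(u/\nu)^p\in A_\infty$ and $\|b\|_{\bmo(\nu)}\le1$, then
\begin{equation}\label{eq:syn2}
\Big\|\frac u\nu\sum_Rc_R(b-\ave{b}_R)\phi_R\Big\|_{L^p}\lesssim\|S(\gamma_R(u)c_R)\|_{L^p}.
\end{equation}
\end{prop}

\begin{proof}
We may assume that $b$ is real. For \eqref{eq:syn1} we take $\nu=1$ and $b=0$.

\textbf{Step 1: sorting the rectangles.} Define $\beta(R)\in\Z^3$ by
$$
\beta_1=\fl{\log_2\gamma_R(u)},\qquad\beta_2=\fl{\log_2\gamma_R(\nu)},\qquad
\beta_3=\fl{2^{-\beta_2}\ave{b}_R}.
$$
For $\beta\in\Z^3$ and a large constant $C$ let
\begin{align*}
Y_\beta&=\{|\log_2u-\beta_1|+|\log_2\nu-\beta_2|+|2^{-\beta_2}b-\beta_3|\le C\},\\
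v_\beta&=2^{-\beta_1}\big(|b-2^{\beta_2}\beta_3|+2^{\beta_2}\big)u/\nu.
\end{align*}
The sets $Y_\beta$ have bounded overlap. By Lemma \ref{lem:RH} and Chebyshev's
inequality, $|R\cap Y_{\beta(R)}|\ge\frac34|R|$.

Choose $s>p$ with $u^s,(u/\nu)^s\in A_\infty$. Suppose that $Q$ is a $\Lambda$-rectangle
with $|Q\cap Y_\beta|\ge\tau|Q|$. Averaging over $Q\cap Y_\beta$ and using the bounds for
mean oscillations, we get $\gamma_Q(u)\sim2^{\beta_1}$, $\gamma_Q(\nu)\sim2^{\beta_2}$ and
$|\ave{b}_Q-2^{\beta_2}\beta_3|\lesssim2^{\beta_2}$, with constants depending on $\tau$.
Hence \eqref{eq:JN} gives
\begin{equation}\label{eq:vb}
\ave{v_\beta^s}_Q\lesssim_\tau1.
\end{equation}

We will prove for all finitely supported $c$ that
\begin{equation}\label{eq:goal}
\Big\|\sum_\beta v_\beta\Big|\sum_{\beta(R)=\beta}c_R\phi_R\Big|\Big\|_{L^p}
\lesssim\|Sc\|_{L^p}.
\end{equation}
Applied to $2^{\beta_1}c_R$, this gives \eqref{eq:syn1}. For \eqref{eq:syn2}, write
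$$
b-\ave{b}_R=(b-2^{\beta_2}\beta_3)+2^{\beta_2}\theta_R,\qquad|\theta_R|\le1,
$$
and apply \eqref{eq:goal} to $2^{\beta_1}c_R$ and to $2^{\beta_1}\theta_Rc_R$.

\textbf{Step 2: atoms.} Let $\Omega_l=\{Sc>2^l\}$. If $c_R\ne0$, there is a unique
$l=l(R)$ with $|R\cap\Omega_l|>|R|/2\ge|R\cap\Omega_{l+1}|$. Put
$$
A_{\beta,l}=\sum_{\beta(R)=\beta,\ l(R)=l}c_R\phi_R,\qquad
G_{\beta,l}=Y_\beta\cap\Omega_l.
$$
The set $G_{\beta,l}$ fills a quarter of each rectangle in this sum. So the rectangles
$7R$ lie in $V_{\beta,l}=\{M_\Lambda1_{G_{\beta,l}}>\alpha\}$ for a fixed $\alpha>0$, and
$|V_{\beta,l}|\lesssim|G_{\beta,l}|$ by the strong maximal theorem.

Take $q>1$ so large that the exponents defined by $1/s_i=1/s+i/q$, $i=1,2,3$, exceed
$p$. Our hypothesis and Lemma \ref{lem:SF}(1) with $F_R=R\setminus\Omega_{l+1}$ give
$$
\|A_{\beta,l}\|_{L^q}\lesssim2^l|G_{\beta,l}|^{1/q}.
$$
By \eqref{eq:vb}, Theorem \ref{thm:cover} applies to $G_{\beta,l}$ and to a constant
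multiple of $v_\beta^{s_1}$, with $r=s/s_1$. It gives
$\int_{V_{\beta,l}}v_\beta^{s_1}\lesssim|G_{\beta,l}|$. By H\"older's inequality,
\begin{equation}\label{eq:atom}
\|v_\beta A_{\beta,l}\|_{L^{s_2}}\lesssim2^l|G_{\beta,l}|^{1/s_2}.
\end{equation}

\textbf{Step 3: summation.} Let
$h_l=\sum_\beta1_{V_{\beta,l}}\lesssim\sum_\beta(\Ms1_{G_{\beta,l}})^2$. Since
$\sum_\beta1_{G_{\beta,l}}\lesssim1_{\Omega_l}$, the Fefferman--Stein inequality gives
$\|h_l\|_{L^q}\lesssim|\Omega_l|^{1/q}$. We have
$$
W_l:=\sum_\beta v_\beta|A_{\beta,l}|
\le h_l\Big(\sum_\beta|v_\beta A_{\beta,l}|^{s_2}\Big)^{1/s_2}.
$$
Together with \eqref{eq:atom}, this shows that $|\{W_l\ne0\}|\lesssim|\Omega_l|$ and
$\|W_l\|_{L^{s_3}}\lesssim2^l|\Omega_l|^{1/s_3}$.

Choose $\delta>0$ with $(1-\delta)s_3>p$. If $\sum_lW_l>2^L$, then either $W_l\ne0$ for
some $l\ge L$, or $W_l\gtrsim2^L2^{\delta(l-L)}$ for some $l<L$. Therefore
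$$
\Big|\Big\{\sum_lW_l>2^L\Big\}\Big|
\lesssim\sum_{l\ge L}|\Omega_l|+\sum_{l<L}2^{(l-L)(1-\delta)s_3}|\Omega_l|.
$$
Multiplying by $2^{Lp}$ and summing over $L$ gives a constant times
$\sum_l2^{lp}|\Omega_l|\sim\|Sc\|_{L^p}^p$. This is \eqref{eq:goal}.
\end{proof}

\subsection*{The maximal function}
Let $\calK=\fl\Lambda$ and $c_R=\prod_i\ave{|f_i|}_{3R}$, so that
$M_\Lambda(\vec f\,)\lesssim\sup_{R\in\calD_\calK}c_R1_R$. By monotone convergence we may
keep only finitely many $R$. The supremum then equals $\sum_Rc_R1_{F_R}$ with disjoint
sets $F_R\subset R$. Apply \eqref{eq:syn1} with $\phi_R=1_{F_R}$, $S=S_\emptyset^*$ and
$u=w$. By Lemma \ref{lem:RH} and H\"older's inequality, there are $1<s_i<p_i$ such that
$$
\gamma_R(w)c_R1_R\lesssim\prod_{i=1}^n\ave{|f_iw_i|}_{s_i,3R}1_R
\le\prod_{i=1}^n(\Ms|f_iw_i|^{s_i})^{1/s_i}.
$$
The unweighted strong maximal theorem completes the proof.

\subsection*{Multipliers and commutators with finite exponents}
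Assume that all $p_i<\infty$, and normalize $\|b\|_{\bmo(\nu)}=1$. Let $U$ be a model
operator and put
$$
c_R^i=|R|^{-1}\ave{f_i,\phi_{i,R}},\qquad
\tilde c_R=|R|^{-1}\ave{(b-\ave{b}_R)f_j,\phi_{j,R}}.
$$
By Lemma \ref{lem:SF}(3), Proposition \ref{prop:transfer} applies to each $\phi_i$ with
$S=S_{B_i}$. Use \eqref{eq:syn1} with the exponent $p_i'$ and $u=w_i^{-1}$. Use
\eqref{eq:syn2} with the exponent $p_j'$ and $u=\lambda_j^{-1}$, so that
$u/\nu=w_j^{-1}$. Dualizing with Lemma \ref{lem:SF}(2), we get
\begin{equation}\label{eq:ana}
\begin{split}
\|S_{B_i}^*(\gamma_R(w_i)c_R^i)\|_{L^{p_i}}&\lesssim\|f_iw_i\|_{L^{p_i}},\\
\|S_{B_j}^*(\gamma_R(\lambda_j)\tilde c_R)\|_{L^{p_j}}&\lesssim\|f_jw_j\|_{L^{p_j}}.
\end{split}
\end{equation}
Since $\gamma_R(w)=\prod_i\gamma_R(w_i)$, it follows from \eqref{eq:syn1}, Lemma
\ref{lem:SF}(4) and H\"older's inequality that
$$
\|U(\vec f\,)w\|_{L^p}
\lesssim\Big\|S_{B_0}\Big(\prod_{i=1}^n\gamma_R(w_i)c_R^i\Big)\Big\|_{L^p}
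\lesssim\prod_{i=1}^n\|f_iw_i\|_{L^{p_i}}.
$$
For the commutator we have
$$
[b,U]_j(\vec f\,)=\sum_R\varepsilon_R\Big(\prod_{i=1}^nc_R^i\Big)(b-\ave{b}_R)\phi_{0,R}
-\sum_R\varepsilon_R\tilde c_R\Big(\prod_{i\ne j}c_R^i\Big)\phi_{0,R}.
$$
The first sum is estimated as before, now with \eqref{eq:syn2} and $u=w$. For the second
sum use \eqref{eq:syn1} with $u=w/\nu=\lambda_j\prod_{i\ne j}w_i$, and then both lines of
\eqref{eq:ana}.

By Proposition \ref{prop:rep}, the truncations of $T$ satisfy \eqref{eq:one} and
\eqref{eq:two} uniformly. In particular, they are uniformly bounded on the unweighted
spaces $L^{q_1}\times\cdots\times L^{q_n}$, $1<q_i<\infty$. Large truncations agree with
$T$ when the $\widehat f_i$ have compact support away from the subspaces $\xi_i^a=0$. So
$T$ extends to these spaces and the truncations converge to it strongly. This applies also
to the input $bf_j$, which lies in some $L^q$ with $q>1$. Fatou's lemma now gives
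\eqref{eq:one} and \eqref{eq:two} for $T$.

\subsection*{Infinite exponents}
We extrapolate, in the spirit of \cite{LMMOV,ALM}. Let $I=\{i\colon p_i=\infty\}$ and
$\kappa=\#I\ge1$. For large $s$ put $1/q=1/p+\kappa/s$ and $1/t=1/p-\kappa/s$. By Lemma
\ref{lem:RH} we can fix $s$ so that $w^t\in A_\infty$ and $w_i^{-s'}\in A_\infty$ for
$i\in I$.

Let $0\le g\le|T(\vec f\,)|w$ be bounded, compactly supported and non-zero, and let
$h=(g/\|g\|_{L^p})^{p/s}$. Apply the Rubio de Francia algorithm for $\Ms$ on $L^2$ to
$h^{s/2}$. It yields $H\ge h$ with $\|H\|_{L^s}\lesssim1$ and
$\ave{H}_{s/2,R}\lesssim\operatorname{ess\,inf}_RH$ for all rectangles $R$. Then
$$
\ave{wH^\kappa}_{q,R}\le\ave{w}_{t,R}\ave{H}_{s/2,R}^\kappa\lesssim\gamma_R(wH^\kappa),
\qquad\ave{(w_iH)^{-1}}_{s',R}\lesssim\gamma_R((w_iH)^{-1})
$$
for $\Lambda$-rectangles $R$ and $i\in I$. So the case of finite exponents applies, with
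uniform constants, after replacing $(p_i,w_i)$ by $(s,w_iH)$ for $i\in I$. We get
$$
\|g\|_{L^p}=\|gh^\kappa\|_{L^q}\le\|T(\vec f\,)wH^\kappa\|_{L^q}
\lesssim\|H\|_{L^s}^\kappa\prod_{i=1}^n\|f_iw_i\|_{L^{p_i}},
$$
which proves \eqref{eq:one}. For \eqref{eq:two}, take $g\le|[b,T]_j(\vec f\,)|w/\nu$, choose
$s$ to suit both tuples, and modify both with the same $H$. This leaves $\nu$ unchanged.

\section{The lower bound}

Let $\Lambda$ be any dilation structure, and let $\theta\in C_c^\infty(\R^d)$ equal one on
$[-1,1]^d$. By \eqref{eq:rho}, the symbols $\prod_i\widehat\theta(2^{-\mu}\xi_i)$,
$\mu\in\Lambda$, satisfy \eqref{eq:symbol} uniformly. Call the corresponding operators
$T_\mu$. If $R$ has scale $\mu$ and the $f_i$ are supported in $R$, then
$T_\mu(\vec f\,)=\prod_i\ave{f_i}_R$ on $R$. Hence a bound for $M_\Lambda$, or a uniform
bound for the $T_\mu$, implies
$$
\|1_Rw\|_{L^p}\prod_{i=1}^n|\ave{f_i}_R|\lesssim\prod_{i=1}^n\|f_iw_i\|_{L^{p_i}}.
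$$
Taking the supremum over the $f_i$ gives $\vec w\in A_{\vec p}$.

Next, let the weights be as in \eqref{eq:two}, let $b$ be locally integrable, and suppose
that all $[b,T_\mu]_j$ have norm at most one. Given $\epsilon\in(0,\frac12)$, Lemma
\ref{lem:RH} provides $F\subset R$ with $|F|\ge(1-\epsilon)|R|$, on which
$w_i\sim_\epsilon\gamma_R(w_i)$ for all $i$ and $\nu\sim_\epsilon\ave{\nu}_R$. On $R$ we have
$$
[b,T_\mu]_j(1_F,\ldots,1_F)=(|F|/|R|)^n(b-\ave{b}_F).
$$
Therefore $\|(b-\ave{b}_F)1_F\|_{L^p}\lesssim_\epsilon\ave{\nu}_R|R|^{1/p}$, and so
$|b-\ave{b}_F|\lesssim_\epsilon\ave{\nu}_R$ on $R$ outside a set of measure $2\epsilon|R|$.
The same conclusion follows for rectangles near $\Lambda$, with $2C_0\epsilon$ in place of
$2\epsilon$. For small $\epsilon$, a constant multiple of $b$ thus satisfies the hypothesis
of Lemma \ref{lem:JN}. The case $u=\nu$, $s=1$ of that lemma gives
$\|b\|_{\bmo(\nu)}\lesssim1$.

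Finally, we show that \eqref{eq:inv} cannot be omitted. The construction is a weighted
variant of Carleson's counterexample \cite{C}, in the recursive form given by Tao \cite{T}.

\begin{exmp}\label{ex:area}
The basis of axis-parallel rectangles of area one in $\R^2$ has an $A_1$ weight $u$ for
which its maximal function is unbounded on every $L^p(u)$, $p<\infty$.

Start from $L_0=0$, $U_0=[0,1)^2$ and $h_0=1$. Given $L=L_l$, let $x',y'$ be the $(L+1)$th
binary digits of $x,y$, and let $\sigma x=2^{L+1}x\bmod1$. Put $L_{l+1}=2L+1$ and
\begin{align*}
U_{l+1}&=\{y'=1,\ (x,\sigma y)\in U_l\}\cup\{x'=1,\ (\sigma x,y)\in U_l\},\\
h_{l+1}(x,y)&=2y'(1-x')h_l(x,\sigma y)+2x'(1-y')h_l(\sigma x,y).
\end{align*}
By induction, $U_l$ is a union of dyadic rectangles of area $2^{-L_l}$. The function $h_l$
is supported in $U_l$, takes values in $\{0,2^l\}$ and depends on the first $L_l$ digits
only.

Moreover, $h_l$ has average one on every dyadic subrectangle of area $2^{-L_l}$. In the
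induction step, by symmetry, the rectangle fixes at most $L$ digits of $x$. It then fixes
$y'$, so only one of the two terms is present, and that term has average one. The two sets
forming $U_{l+1}$ are independent, so $|U_{l+1}|=|U_l|-|U_l|^2/4$ and $|U_l|\to0$.

Stretch the $l$th square horizontally by $2^{L_l}$. Translate the resulting boxes so that
they are more than one unit apart in both coordinates, and let $u=1+\sum_lh_l$. Then
$\ave{u}_R\lesssim1\le u$ whenever $|R|=1$. For $l\ge1$ the maximal function of the indicator
of $G_l=U_l\cap\{h_l=0\}$ is at least $1/2$ on $U_l$, while $u(G_l)/u(U_l)\to0$.
\end{exmp}

\section{The covering estimate}

It remains to prove Theorem \ref{thm:cover}. Functions in this section are real, $r>1$, and
$v\ge0$ is arbitrary. The dyadic grids are arbitrary as well.

\subsection{A square function inequality}
When $D_k$ is a martingale, the next lemma is a form of Wilson's inequality \cite{W}. We
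allow an inequality in the recursion so that we can treat the distance from a running
maximum, as is done in pathwise proofs of Doob's inequality.

\begin{lem}\label{lem:bell}
On $\R^{d_a}$ let $D_k=E_kD_k$ and $z_k=\Delta_kz_k$ be $L^2$ functions with $D_{-L}=0$ and
$|D_{k+1}|\le|D_k+z_k|$ for $-L\le k<L$. Then
$$
\int D_L^2v\lesssim_r\sum_{k=-L}^{L-1}\int z_k^2(E_kv^r)^{1/r}.
$$
\end{lem}

\begin{proof}
By approximation we may assume that $v$ is bounded above and away from zero. Let
$u_k=(E_kv^r)^{1/r}$ and $\delta_k=u_{k+1}-u_k$. The ratio $y=u_{k+1}^r/u_k^r$ satisfies
$E_ky=1$ and $0\le y\le2^d$. In this range, strict concavity gives
$$
y^{1/r}\le1+(y-1)/r-c(y^{1/r}-1)^2
$$
with $c=c(r,d)>0$. Hence $E_ku_{k+1}\le u_k-cu_k^{-1}E_k\delta_k^2$. Using $E_kz_k=0$, we get
\begin{align*}
E_k(D_{k+1}^2u_{k+1})
&\le D_k^2E_ku_{k+1}+2D_kE_k(z_k\delta_k)+E_k(z_k^2u_{k+1})\\
&\le D_k^2u_k+(c^{-1}+2^d)u_kE_kz_k^2.
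\end{align*}
The last step used $2|D_kz_k\delta_k|\le cD_k^2\delta_k^2/u_k+u_kz_k^2/c$. Integrate, sum
over $k$ and note that $E_Lv\le u_L$.
\end{proof}

Let $M^Bg=\sup_{l\in\Z^B}|E_l^Bg|$, with the absolute value outside the average.

\begin{prop}\label{prop:wilson}
For $B\subset\{1,\ldots,N\}$ and $g\in L^2(\R^d)$ we have
$$
\int(M^Bg)^2v\lesssim_r\sum_{l\in\Z^B}\int|\Delta_l^Bg|^2(E_l^Bv^r)^{1/r}.
$$
\end{prop}

\begin{proof}
We use induction on $\#B$, the case $B=\emptyset$ being trivial. By Fatou's lemma we may
assume that $\Delta_l^Bg=0$ unless $|l|_\infty<L$. All suprema are then over finite sets.

Write $B=B'\cup\{a\}$ with $a\notin B'$, and freeze the variables other than $x^a$. The
vectors $X_k=(E_{l'}^{B'}E_k^ag)_{l'}$ form a martingale with values in a finite dimensional
$\ell^\infty$ space. Set
$$
D_k=\max_{k'\le k}\|X_{k'}\|-\|X_k\|,\qquad\text{so that}\qquad M^Bg=M^{B'}g+D_L.
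$$
Choose a signed coordinate functional $\ell_k$, depending measurably on $X_k$ only, with
$\ell_k(X_k)=\|X_k\|$. Then $z_k=-\ell_k(X_{k+1}-X_k)$ is a scalar martingale difference,
$|z_k|\le M^{B'}\Delta_k^ag$, and $\|X_{k+1}\|\ge\|X_k\|-z_k$. Thus
$$
D_{k+1}=(D_k+\|X_k\|-\|X_{k+1}\|)_+\le|D_k+z_k|.
$$
Lemma \ref{lem:bell} now gives
$$
\int D_L^2v\lesssim\sum_k\int(M^{B'}\Delta_k^ag)^2(E_k^av^r)^{1/r}.
$$
Applying the induction hypothesis to each term, with the weight $(E_k^av^r)^{1/r}$, gives
the required bound for $D_L$. For the other term, the induction hypothesis gives
$$
\int(M^{B'}g)^2v\lesssim\sum_{l'}\int|\Delta_{l'}^{B'}g|^2(E_{l'}^{B'}v^r)^{1/r}.
$$
We conclude by applying Lemma \ref{lem:bell} to the martingales $E_k^a\Delta_{l'}^{B'}g$, with
the weights $(E_{l'}^{B'}v^r)^{1/r}$.
\end{proof}

\subsection{Passing to the rectangles of the basis}
Let $\Lambda$ be as in Theorem \ref{thm:cover}, put $\mathbf1=(1,\ldots,1)$ and
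$\Lambda'=\Lambda-3\cdot\mathbf1$, and define
$$
\mathsf Mg=\sup_{\mu\in\Lambda'}|E_{\fl\mu+\mathbf1}g|.
$$
By the one-third trick, a rectangle of scale $\mu$ lies in a rectangle of scale
$\fl\mu-2\cdot\mathbf1$ from one of $3^d$ fixed dyadic grids. So $M_\Lambda1_G$ is at most
$8^d$ times the maximum of $\mathsf M1_G$ over these grids. It therefore suffices to prove the
theorem for $\mathsf M$ in one grid. Martingale convergence in the direction $e$ shows that
$|g|\le\mathsf Mg$.

Apply Lemma \ref{lem:part} to $\Lambda'$. For a dyadic rectangle $Q$ of scale $k\in\calK_B$ let
$$
\Pi_{B,Q}g=1_Q\Delta_k^BE_k^{B^c}g.
$$
Since $\Delta_k^BE_k^{B^c}=\sum_{t\in Z_{B,k}}\Delta_t$, these are mutually orthogonal
projections whose sum is the identity on $L^2$. All the rectangles $Q$ are near $\Lambda$.

\begin{prop}\label{prop:adapted}
For $g\in L^2(\R^d)$ we have
$$
\int(\mathsf Mg)^2v\lesssim_r\sum_{B,Q}\ave{v}_{r,Q}\|\Pi_{B,Q}g\|_{L^2}^2.
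$$
\end{prop}

\begin{proof}
Let $g_B=\sum_Q\Pi_{B,Q}g$, let $\mu\in\Lambda'$, and let $Q$ have scale $k\in\calK_B$. If
$\mu_B\ge k_B$, then $\mu\ge k$ by \eqref{eq:key}, and both $E_{\fl\mu+\mathbf1}$ and
$E_{\fl\mu+\mathbf1}^B$ fix $\Pi_{B,Q}g$. Otherwise both annihilate it. Hence
$$
\mathsf Mg\le\sum_BM^Bg_B.
$$
Apply Proposition \ref{prop:wilson} to $g_B$. As $k\mapsto k_B$ is injective, the resulting
bound is
$$
\sum_Q\int_Q|\Pi_{B,Q}g|^2(E_{k(Q)}^Bv^r)^{1/r}.
$$
On $Q$, the first factor depends only on the variables in $B$ and the second only on the
others. By Jensen's inequality, the average of the second factor over $Q$ is at most
$\ave{v}_{r,Q}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Write $1_G=g_1+g_2$, where $g_2$ is the sum of the $\Pi_{B,Q}1_G$ with
$\ave{1_G}_Q<C_0\tau$. Each $Q$ occurring in $g_1$ lies in a $\Lambda$-rectangle of comparable
measure to which the hypothesis applies, so $\ave{v^r}_Q\le C_0$. By Proposition
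\ref{prop:adapted},
\begin{equation}\label{eq:g1}
\int(\mathsf Mg_1)^2v\lesssim_r|G|.
\end{equation}
By orthogonality and the same proposition, now with the weight $1_G$ and $r=2$,
$$
\|g_2\|_{L^2}^2=\int_Gg_2\le|G|^{\frac12}\Big(\int_G(\mathsf Mg_2)^2\Big)^{\frac12}
\lesssim\tau^{\frac14}|G|^{\frac12}\|g_2\|_{L^2}.
$$
Thus $\|g_2\|_{L^2}^2\lesssim\tau^{1/2}|G|$. By the strong maximal theorem we can fix
$\tau=\tau(\alpha,d,e)$ so that $|\{\mathsf Mg_2>\alpha/2\}|\le|G|/2$.

Let $V(G)=\{\mathsf M1_G>\alpha\}$ and $G'=G\cap\{\mathsf Mg_2>\alpha/2\}$. Consider a rectangle
$R$ from the definition of $\mathsf M$ with $\ave{1_G}_R>\alpha$. If $\ave{g_2}_R>\alpha/2$, then
$R\cap G=R\cap G'$, and so $R\subset V(G')$. Otherwise $R\subset\{\mathsf Mg_1>\alpha/2\}$. By
\eqref{eq:g1},
$$
\int_{V(G)\setminus V(G')}v\lesssim|G|,\qquad|G'|\le|G|/2.
$$
The hypothesis passes to subsets of $G$, so we can iterate. We obtain decreasing sets
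$G^{(l)}$ with $|G^{(l)}|\le2^{-l}|G|$. Since $|V(G^{(l)})|\lesssim|G^{(l)}|\to0$, the sets
$V(G^{(l)})\setminus V(G^{(l+1)})$ cover almost all of $V(G)$. Therefore
$$
\int_{V(G)}v\lesssim\sum_{l\ge0}2^{-l}|G|\lesssim|G|.
$$
This proves Theorem \ref{thm:cover}, and with it Theorem \ref{thm:main} and Corollary
\ref{cor:muck}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALM} E. Airta, K. Li, H. Martikainen, \emph{Two-weight inequalities for multilinear
commutators in product spaces}, arXiv preprint, September 2021.

\bibitem{ALM2} E. Airta, K. Li, H. Martikainen, \emph{Zygmund dilations: bilinear analysis and
commutator estimates}, arXiv:2301.13655.

\bibitem{C} L. Carleson, \emph{A counter example for measures bounded on $H^p$ for the
bi-disc}, Mittag-Leffler Report 7, 1974.

\bibitem{CF} S.-Y. A. Chang, R. Fefferman, \emph{A continuous version of duality of $H^1$ with
BMO on the bidisc}, Ann. of Math. (2) 112 (1980).

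\bibitem{DLOPW} X. T. Duong, J. Li, Y. Ou, J. Pipher, B. D. Wick, \emph{Weighted estimates of
singular integrals and commutators in the Zygmund dilation setting}, arXiv:1905.00999.

\bibitem{F} R. Fefferman, \emph{Some weighted norm inequalities for C\'ordoba's maximal
function}, Amer. J. Math. 106 (1984).

\bibitem{FP} R. Fefferman, J. Pipher, \emph{Multiparameter operators and sharp weighted
inequalities}, Amer. J. Math. 119 (1997).

\bibitem{FLM} B. Foster, K. Li, H. Martikainen, \emph{Flag multiresolutions: $T1$, paraproducts
and commutators}, arXiv:2609.38092.

\bibitem{HLP} P. Hagelstein, T. Luque, I. Parissis, \emph{Tauberian conditions, Muckenhoupt
weights, and differentiation properties of weighted bases}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{HLW} Y. Han, C.-C. Lin, X. Wu, \emph{Boundedness of singular integrals with flag
kernels on weighted flag Hardy spaces}, Pacific J. Math. 302 (2019).

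\bibitem{HLMV} T. Hyt\"onen, K. Li, H. Martikainen, E. Vuorinen, \emph{Multiresolution analysis
and Zygmund dilations}, arXiv:2203.15777.

\bibitem{J} B. Jawerth, \emph{Weighted inequalities for maximal operators: linearization,
localization and factorization}, Amer. J. Math. 108 (1986).

\bibitem{LOPTT} A. K. Lerner, S. Ombrosi, C. P\'erez, R. H. Torres, R. Trujillo-Gonz\'alez,
\emph{New maximal functions and multiple weights for the multilinear Calder\'on--Zygmund
theory}, Adv. Math. 220 (2009).

\bibitem{LMMOV} K. Li, J. M. Martell, H. Martikainen, S. Ombrosi, E. Vuorinen, \emph{End-point
estimates, extrapolation for multilinear Muckenhoupt classes, and applications}, Trans. Amer.
Math. Soc. 374 (2021).

\bibitem{LMV} K. Li, H. Martikainen, E. Vuorinen, \emph{Genuinely multilinear weighted
estimates for singular integrals in product spaces}, Adv. Math. 393 (2021).

\bibitem{MPTT} C. Muscalu, J. Pipher, T. Tao, C. Thiele, \emph{Multi-parameter paraproducts},
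Rev. Mat. Iberoam. 22 (2006).

\bibitem{NRSW} A. Nagel, F. Ricci, E. M. Stein, S. Wainger, \emph{Algebras of singular integral
operators with kernels controlled by multiple norms}, Mem. Amer. Math. Soc. 256 (2018).

\bibitem{P} C. P\'erez, \emph{Weighted norm inequalities for general maximal operators},
Publ. Mat. 35 (1991).

\bibitem{RS} F. Ricci, E. M. Stein, \emph{Multiparameter singular integrals and maximal
functions}, Ann. Inst. Fourier 42 (1992).

\bibitem{S} J.-O. Str\"omberg, \emph{Bounded mean oscillation with Orlicz norms and duality of
Hardy spaces}, Indiana Univ. Math. J. 28 (1979).

\bibitem{T} T. Tao, \emph{Dyadic product $H^1$, BMO, and Carleson's counterexample},
expository note.

\bibitem{W} M. Wilson, \emph{Weighted Littlewood--Paley theory and exponential-square
integrability}, Lecture Notes in Math. 1924, Springer, 2008.

\end{thebibliography}

\end{document}
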